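\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}

\title{Unrecognizable 4-manifolds from wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tancer proved that no algorithm decides whether a triangulated $4$-manifold is
homeomorphic to $\#_9(S^2\times S^2)$. We give a short proof of this theorem.
It starts from an arbitrary finitely presented group with undecidable word
problem and merges all its relations into one by placing them in different
coordinates of a wreath product. Neither Borisov's group nor Matiyasevich's
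semigroup is needed. In a separate last section we refine the construction and
show that $S^2\times S^2$ itself is unrecognizable.
\end{abstract}

\section{Introduction}

\paragraph{Unrecognizable $4$-manifolds.}
A closed manifold $M$ is \emph{unrecognizable} if no algorithm can tell which
triangulated manifolds are homeomorphic to $M$. By the work of
Markov~\cite{Mar}, the connected sum $\#_k(S^2\times S^2)$ is unrecognizable for
large $k$. The case $k=0$, the $4$-sphere, is a well-known open problem, and
this has motivated efforts to lower $k$. Gordon~\cite{Gor} reached $k=12$,
Tancer~\cite{Tan} reached $k=9$, and Kegel, Li and Ren~\cite{KLR} reached $k=7$.
A note added to~\cite{FHK} in November 2026 reports two further results. Gordon
obtained $k=7$ for PL homeomorphism using the group from~\cite{KLR}, and Ren
obtained $k=2$ both for homeomorphism and for PL homeomorphism. We have not seen
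these two manuscripts, so we cannot compare our method with theirs.

\paragraph{Group presentations and earlier proofs.}
Following~\cite{Tan}, a presentation with $n$ generators and $m$ relations has
\emph{deficiency} $m-n$. An \emph{Adian--Rabin set} is a recursively enumerable
set of finite presentations on which triviality of the presented group is
undecidable.

The proofs in~\cite{Gor,Tan,KLR} construct small Adian--Rabin sets. They all
start from Matiyasevich's semigroup with three relations~\cite{Mat} and from
Borisov's simulation of this semigroup in a group~\cite{Bor}. Tancer modifies
the simulation and then re-encodes the generators, which requires a long
analysis of van Kampen diagrams. Kegel, Li and Ren instead add two HNN
extensions to Borisov's group, which requires finding presentations of the four
associated subgroups.

\paragraph{Our approach.}
We keep Tancer's division into a topological and an algebraic statement, and we
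prove both.

\begin{theorem}[Tancer]\label{t:top}
If some Adian--Rabin set consists of presentations of deficiency $k$, then
$\#_k(S^2\times S^2)$ is unrecognizable.
\end{theorem}

\begin{theorem}\label{t:seven}
Some Adian--Rabin set consists of presentations of deficiency $7$.
\end{theorem}

The value $7$ agrees with~\cite{KLR}; our contribution here is the proof.
Repeating a relation raises the deficiency by one and keeps the group, so $7$
may be replaced by any larger number. In particular, we recover both Tancer's
set of deficiency $9$ and his main result.

\begin{corollary}\label{c:nine}
The manifold $\#_k(S^2\times S^2)$ is unrecognizable for every $k\geq 7$, in
particular for $k=9$.
\end{corollary}

With some more work, the same idea goes below the bounds for homeomorphism
listed above. Deficiency $1$ was suggested as a possibility in~\cite{Tan}.

\begin{theorem}\label{t:one}
Some Adian--Rabin set consists of presentations with $3$ generators and $4$
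relations. Consequently, $\#_k(S^2\times S^2)$ is unrecognizable for every
$k\geq1$.
\end{theorem}

As in~\cite{Tan}, these statements concern homeomorphism, not PL homeomorphism.

\paragraph{Proof method.}
Take many commuting copies of a free group, write the $j$th relator of a given
group in the $j$th copy, and declare the product of these words trivial. This
one relation makes each of the original relators central, which is enough for
undecidability. If the copies are permuted $2$-transitively, a bounded number
of relations makes them all commute. Hence the size of the group we start with
is irrelevant.

Several ingredients are borrowed. Presentations of permutational wreath products
in terms of orbits on pairs appear in de Cornulier's paper~\cite{Cor}.
Guralnick, Kantor, Kassabov and Lubotzky~\cite{GKKL} use affine groups in a
similar way to present alternating groups with few relations. Passing from the
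word problem to triviality by a commutator and amalgamated products is the usual
Adian--Rabin scheme; see~\cite{Mil}. For Theorem~\ref{t:top} we use the same
manifold as Tancer, and his idea of applying Freedman's theorem. We shorten the
computation of the intersection form by the classical Mayer--Vietoris argument
for a hypersurface in a sphere. It replaces Rohlin's theorem, the classification
of indefinite forms, and Stiefel--Whitney classes.

\paragraph{Organization of the paper.}
Sections~\ref{s:top} and~\ref{s:seven} prove Theorems~\ref{t:top}
and~\ref{t:seven}, and together they are the whole proof of
Corollary~\ref{c:nine}. Section~\ref{s:one} is needed only for
Theorem~\ref{t:one}.

\paragraph{Terminology used.}
Our references are~\cite{RS} for PL topology and~\cite{LS} for group theory. We
write $[u,v]=uvu^{-1}v^{-1}$. Two subgroups \emph{commute} if they commute
elementwise. Two group elements are \emph{independent} if they form a basis of a
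subgroup isomorphic to $\Z^2$.

\section{From deficiency to 4-manifolds}\label{s:top}

We use Freedman's theorem in the following form.

\begin{theorem}[{\cite[Theorem~1.5]{Fre}, \cite[Section~10.1]{FQ}}]
\label{t:freedman}
Closed simply connected $4$-manifolds with isomorphic even intersection forms
are homeomorphic.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:top}]
Given a presentation of deficiency $k$ of a group $G$, we will compute a
triangulated closed $4$-manifold $M$ which is homeomorphic to
$\#_k(S^2\times S^2)$ exactly when $G$ is trivial.

Triangulate the presentation complex. This gives a connected simplicial complex
$K$ of dimension at most $2$ with $\pi_1(K)\cong G$ and $\chi(K)=1+k$. The
boundary of a cyclic $6$-polytope is a PL $5$-sphere in which any three vertices
span a triangle~\cite[Chapter~0]{Zie}. Taking enough vertices, we thus get $K$
as a subcomplex of an explicitly triangulated $S^5$.

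Let $W$ be the simplicial neighborhood of $K$ in the second barycentric
subdivision, and let $W'$ be the closure of its complement. Since $W$ is a
regular neighborhood~\cite[Chapter~3]{RS}, both $W$ and $W'$ are compact
orientable $5$-manifolds with a common boundary $M$. Moreover, $W$ deformation
retracts to $K$, and $W\setminus K$ deformation retracts to $M$. As $K$ has
codimension at least $3$, general position shows that $W\setminus K$ is
connected and $\pi_1(W\setminus K)\cong\pi_1(W)$. Hence $M$ is connected and
$\pi_1(M)\cong G$. This settles the case of nontrivial $G$.

Let $G$ be trivial. Then $H^2(M)$ is free abelian, and the Mayer--Vietoris
sequence of $S^5=W\cup W'$ shows that restriction gives an isomorphism
\[
 H^2(W)\oplus H^2(W')\cong H^2(M).
\]
The first summand has rank $\chi(K)-1=k$. The intersection form vanishes on each
summand, because the fundamental class of $M$ maps to zero in $H_4(W)$ and in
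$H_4(W')$. Its matrix is therefore
$\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$.
By Poincar\'e duality this matrix is unimodular, so $B$ is a $k\times k$ matrix
invertible over $\Z$. After a change of basis in the second summand, $B$ is the
identity. This is the intersection form of $\#_k(S^2\times S^2)$. It is even,
and Theorem~\ref{t:freedman} applies.
\end{proof}

\begin{remark}
As in~\cite{CL,Tan}, the conclusion extends to $X\mathbin{\#}(\#_k(S^2\times
S^2))$ for any closed connected triangulated $4$-manifold $X$. Use
$X\mathbin{\#}M$ in place of $M$. If $G$ is nontrivial, then $\pi_1(X)*G$ needs
more generators than $\pi_1(X)$ by Grushko's theorem.
\end{remark}

\section{Construction of an Adian--Rabin set}\label{s:seven}

This section proves Theorem~\ref{t:seven} from three textbook facts.
\begin{enumerate}[(a)]
\item Some finitely presented group has undecidable word problem
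(Novikov--Boone; \cite[Section~IV.7]{LS}).
\item Every finitely presented group embeds in a finitely presented group
generated by two elements of infinite order (Higman--Neumann--Neumann;
\cite[Theorem~IV.3.1]{LS}).
\item Both factors embed in a free product with amalgamation
\cite[Theorem~IV.2.6]{LS}.
\end{enumerate}

\paragraph{Word problem for groups.}
Fix a group $G_0$ as in (a). By (b), embed the free product $G_0*\langle
e\rangle$, where $e$ has infinite order, in a group
\[
 Q=\langle x,y\mid r_1,\dots,r_m\rangle
\]
with $x$ and $y$ of infinite order. Fix words in $x,y$ representing $e$ and the
generators of $G_0$. For a word $w$ in the generators of $G_0$ we then obtain a
word $z_w:=[w,e]$ in $x,y$. If $w\neq1$ in $G_0$, then $z_w$ has infinite order
in $G_0*\langle e\rangle$, and hence in $Q$.

\paragraph{Merging the relations.}
The construction rests on the following observation.

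\begin{lemma}\label{l:central}
Let $H$ be generated by pairwise commuting subgroups $H_1,\dots,H_\ell$, and let
$h_j\in H_j$. If $h_1\cdots h_\ell$ lies in the center $Z(H)$, then so does
every $h_j$.
\end{lemma}

\begin{proof}
The subgroup $H_j$ commutes with the product and with all factors other than
$h_j$, so it commutes with $h_j$. The other subgroups commute with $h_j$ by
assumption.
\end{proof}

Fix an odd prime $p>m$ and a primitive root $g$ modulo $p$. The permutations
$\tau(i)=i+1$ and $\gamma(i)=gi$ generate the affine group $A$ of $\Z/p$, which
is transitive on ordered pairs of distinct points. Abbreviate $x_i=a^ixa^{-i}$
and $y_i=a^iya^{-i}$. Let $\EE$ be the presentation with generators $a,b,x,y$
and the eight relations
\begin{gather}
 a^p=1,\qquad bab^{-1}=a^g,\qquad [b,x]=1,\qquad [b,y]=1,\label{e:action}\\
 [x_0,x_1]=1,\qquad [x_0,y_1]=1,\qquad [y_0,y_1]=1,\label{e:commute}\\
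 r_1(x_1,y_1)\,r_2(x_2,y_2)\cdots r_m(x_m,y_m)=1.\label{e:long}
\end{gather}
Let $E$ be the group it presents.

\begin{proposition}\label{p:E}
If $w=1$ in $G_0$, then $z_w=1$ in $E$. Otherwise, $z_w$ and $t$ are independent
in $E$ for each $t\in\{b,x_1,y_1\}$.
\end{proposition}

\begin{proof}
By~\eqref{e:action}, the indices of $x_i$ and $y_i$ can be read modulo $p$, and
conjugation by $a$ and by $b$ acts on them as $\tau$ and $\gamma$, respectively.
Conjugating~\eqref{e:commute} and using transitivity on pairs, we see that the
subgroups $H_i=\langle x_i,y_i\rangle$, $i\in\Z/p$, commute pairwise. Let $H$ be
the subgroup they generate. By~\eqref{e:long} and Lemma~\ref{l:central}, each
$r_j(x_j,y_j)$ lies in $Z(H)$. Since $a$ normalizes $H$, so does each
$r_j(x,y)$. Thus $x$ and $y$ satisfy the relations of $Q$ in $H/Z(H)$. If $w=1$
in $G_0$, it follows that $w\in Z(H)$, and so $z_w=[w,e]=1$.

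Now let $w\neq1$ in $G_0$. As $z_w\in H_0$, it commutes with $b$, $x_1$ and
$y_1$. Consider the group $(Q^{\Z/p}\rtimes A)\times\Z$, where $A$ permutes the
coordinates. Send $x,y$ to their copies in coordinate $0$, send $a$ to $\tau$,
and send $b$ to $\gamma$ times a generator of $\Z$. This respects
\eqref{e:action}--\eqref{e:long}, so it defines a homomorphism on $E$. The image
of $z_w$ lies in coordinate $0$ and has infinite order. The images of $x_1$ and
$y_1$ lie in coordinate $1$ and have infinite order. The image of $b$ projects
to a generator of $\Z$. Hence, for each choice of $t$, the equality
$z_w^it^j=1$ forces $i=j=0$.
\end{proof}

\paragraph{From the word problem to triviality.}
Let $z,t$ be words in the generators of a presentation $\PP$. We write
$\PP[z\to t]$ for the presentation obtained by adding two new generators $c,d$
and three relations
\begin{equation}\label{e:trefoil}
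 c^2=d^3,\qquad z=cd^{-1},\qquad t=c^2 .
\end{equation}

\begin{lemma}\label{l:trefoil}
Together with $z=1$, the relations~\eqref{e:trefoil} imply $c=d=t=1$. If $z$ and
$t$ are independent in the group of $\PP$, then this group embeds in the group
of $\PP[z\to t]$.
\end{lemma}

\begin{proof}
If $z=1$, then $c=d$ and $c^2=c^3$, which gives the first claim. In the trefoil
group $T=\langle c,d\mid c^2=d^3\rangle$, the element $c^2$ is central. It has
infinite order, as the homomorphism to $\Z$ with $c\mapsto3$, $d\mapsto2$ shows.
The element $cd^{-1}$ has infinite order in $T/\langle c^2\rangle\cong\Z/2*\Z/3$.
So $cd^{-1}$ and $c^2$ are independent in $T$. If $z$ and $t$ are independent
too, then $\PP[z\to t]$ presents a free product with amalgamation over $\Z^2$,
and (c) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:seven}]
For a word $w$ in the generators of $G_0$, set
\[
 \PP_w:=\EE[z_w\to b][z_w\to x_1][z_w\to y_1].
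\]
This presentation is computable from $w$. It has $4+6=10$ generators and
$8+9=17$ relations.

If $w=1$ in $G_0$, then $z_w=1$ by Proposition~\ref{p:E}. By
Lemma~\ref{l:trefoil}, the six new generators and $b,x_1,y_1$ are trivial, and
hence so are $x$ and $y$. Now~\eqref{e:action} gives $a^p=a^{g-1}=1$. Since
$g\not\equiv1\pmod p$, we get $a=1$. Thus $\PP_w$ presents the trivial group.

If $w\neq1$ in $G_0$, then Proposition~\ref{p:E} and three applications of
Lemma~\ref{l:trefoil} show that the infinite group $E$ embeds in the group of
$\PP_w$. (Embeddings preserve independence.) As the word problem of $G_0$ is
undecidable, the presentations $\PP_w$ form an Adian--Rabin set.
\end{proof}

This completes the proof of Corollary~\ref{c:nine}.

\section{Modifications giving deficiency 1}\label{s:one}

We now prove Theorem~\ref{t:one} by compressing the presentations $\PP_w$ once
more. There are three savings. Working modulo $p^2$ lets a single letter $x$
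supply all generators of all copies, so one relation
replaces~\eqref{e:commute}. The long relation is combined with the relation on
the order of $a$. Finally, $[b,x]=1$ will follow from~\eqref{e:trefoil}.

We reset the notation, write $\PP_w=\langle S\mid r_1,\dots,r_m\rangle$, and let
$G$ be the group it presents. The previous proof shows that $G$ is normally
generated by the commutator $z_w$, so $G=[G,G]$. It also shows that if $G$ is
nontrivial, then some generator in $S$ has infinite order.

For an odd prime $p>m+1$, let $N=p^2$ and let $g$ be a primitive root modulo
$N$. The permutations $\tau(i)=i+1$ and $\gamma(i)=gi$ generate the affine group
$A$ of $\Z/N$. This group permutes the residue classes modulo $p$. Let
$C\subseteq\Z/N$ be the class of $0$.

\paragraph{An asymmetric labelling.}
The stabilizer of $C$ in $A$ permutes the points of $C$. We therefore need to
place the generators of $G$ on $C$ so that these symmetries do no harm.

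\begin{lemma}\label{l:label}
If $p$ is large enough, there is a function $q\colon\Z/N\to S\sqcup\{1\}$, equal
to $1$ outside $C$, with the following property. For every $s\in S$ and every
$\alpha\in A$ not fixing $C$ pointwise, some $i\in C$ satisfies $q(i)=s$ and
$q(\alpha(i))=1$.
\end{lemma}

\begin{proof}
If $i\mapsto\lambda i+\mu$ fixes two points of $C$, then $\lambda\equiv1\pmod
p$, so it acts on $C$ as a translation and hence as the identity. Thus any
$\alpha$ as in the statement moves at least $p-1$ points of $C$. Greedily select
at least $(p-1)/3$ of these points $i$ so that the pairs $\{i,\alpha(i)\}$ are
disjoint.

Choose the values of $q$ on $C$ independently and uniformly at random, and put
$n=|S|$. For given $s$ and $\alpha$, the selected points succeed independently,
each with probability at least $(n+1)^{-2}$. Since $|A|<p^4$, the function $q$
fails with probability at most $np^4(1-(n+1)^{-2})^{(p-1)/3}$. This is less than
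$1$ for large $p$.
\end{proof}

Fix such $p$ and $q$; they do not depend on $w$. Taking $\alpha=\tau$ shows that
$q$ attains every value in $S$. Let $\Omega=\{q\circ\alpha:\alpha\in A\}$. Each
$\omega\in\Omega$ equals $1$ outside a single residue class modulo $p$.

Let $F$ be the free group on letters $X_i$, $i\in\Z/N$, with $A$ acting by
$\alpha(X_i)=X_{\alpha(i)}$, and let $F_0=\langle X_i:i\in C\rangle$. Each
$\omega\in\Omega$ defines a homomorphism $\bar\omega\colon F\to G$ by
$X_i\mapsto\omega(i)$. The normal subgroup
$R=\bigcap_{\omega\in\Omega}\ker\bar\omega$ is $A$-invariant.

\begin{lemma}\label{l:words}
One can compute words $v_0,\dots,v_m\in F_0\cap R$ such that
\begin{enumerate}[(i)]
\item $v_0\in X_0[F,F]$ and $v_1,\dots,v_m\in[F,F]$; and
\item if $G$ is trivial, then the only $A$-invariant normal subgroup of $F$
containing $v_0,\dots,v_m$ is $F$.
\end{enumerate}
\end{lemma}

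\begin{proof}
We begin with the standard commutator argument for direct powers of perfect
groups; compare~\cite{Bri}. Call a normal subgroup of $F_0$ \emph{full} if $\bar
q$ maps it onto $G$. If $U$ and $V$ are full, then so are $[U,V]$ and $U\cap
V\supseteq[U,V]$, because $G=[G,G]$. By Lemma~\ref{l:label}, $F_0$ is full, and
so is $F_0\cap\ker\bar\omega$ for every $\omega\in\Omega\setminus\{q\}$. (If
$\alpha$ fixes $C$ pointwise, then $q\circ\alpha=q$.) Hence for each $s\in S$
there is $u_s\in[F_0,F_0]$ with
\[
 \bar q(u_s)=s,\qquad \bar\omega(u_s)=1\quad\text{for all
 }\omega\in\Omega\setminus\{q\}.
\]
We find such words by exhaustive search, since the equalities valid in $G$ are
recursively enumerable. For $j\geq1$, let $v_j$ be obtained from $r_j$ by
substituting $u_s$ for each letter $s$. Then $v_j\in[F_0,F_0]\cap R$.

For each $\omega\in\Omega$ with $\omega(0)\in S$, choose $\alpha_\omega\in A$
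with $\omega\circ\alpha_\omega=q$. Then $\alpha_\omega^{-1}(0)\in C$, so
$\alpha_\omega$ preserves $C$. Multiplying over these $\omega$ in any order, set
\[
 u=\prod_\omega\alpha_\omega(u_{\omega(0)})\in[F_0,F_0],\qquad v_0=X_0u^{-1}.
\]
For $\eta\in\Omega$ we have $\eta\circ\alpha_\omega=q$ exactly when
$\eta=\omega$. So $\bar\eta$ sends the factor indexed by $\omega$ to $\omega(0)$
if $\eta=\omega$, and to $1$ otherwise. Hence $\bar\eta(u)=\bar\eta(X_0)$ for
all $\eta\in\Omega$, that is, $v_0\in R$. Property (i) holds by construction.

For (ii), let $L$ be such a subgroup. Then $s\mapsto u_sL$ defines a
homomorphism $G\to F/L$. If $G$ is trivial, $L$ therefore contains every $u_s$.
It then contains $u$, hence $X_0$, and hence every $X_i$.
\end{proof}

\paragraph{The presentation.}
Put
\[
 f=\tau(v_0)\,\tau^2(v_1)\cdots\tau^{m+1}(v_m)\in R\cap X_1[F,F].
\]
As $m+1<p$, the index of each letter $X_i$ of $f$ is a unit, say $i=g^\ell$ in
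$\Z/N$. Let $\hat f$ arise from $f$ by replacing each such letter with
$b^\ell(axa^{-1})b^{-\ell}$. Since $g-1$ is a unit modulo $N$, we can choose an
integer $h$ with $h(g-1)\equiv1\pmod N$. Let $E'$ be the group presented by
\[
 \EE'=\langle a,b,x\mid [b,x]=1,\ \ [x,axa^{-1}]=1,\ \ ba^hb^{-1}=a^{h+1},\ \
 a^N=\hat f\,\rangle.
\]

\begin{proposition}\label{p:E'}
If $G$ is trivial, then $x=1$ in $E'$. Otherwise, $x$ and $b$ are independent in
$E'$.
\end{proposition}

\begin{proof}
The element $x$ commutes with $b$ and with $axa^{-1}$, and hence with $\hat
f=a^N$. So $x_i=a^ixa^{-i}$ depends only on $i$ modulo $N$, and $a^N$ commutes
with every $x_i$. Next, $bx_{hi}b^{-1}=x_{(h+1)i}=x_{ghi}$. As $h$ is a unit
modulo $N$, this gives $bx_ib^{-1}=x_{gi}$ for all $i$. Thus the homomorphism
$\varphi\colon F\to E'$, $X_i\mapsto x_i$, turns $\tau$ and $\gamma$ into
conjugation by $a$ and $b$, and $\varphi(f)=\hat f=a^N$.

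Conjugating $[x_0,x_1]=1$, we get $[x_i,x_j]=1$ whenever $i\not\equiv j\pmod p$.
So $H=\varphi(F)$ is generated by the pairwise commuting subgroups
$\varphi(\tau^j(F_0))$, $0\leq j<p$. Since $\varphi(f)=a^N\in Z(H)$,
Lemma~\ref{l:central} shows that each $\tau^{j+1}(v_j)$ lies in
$L=\varphi^{-1}(Z(H))$. The subgroup $L$ is normal and $A$-invariant, so it
contains each $v_j$.

If $G$ is trivial, then $L=F$ by Lemma~\ref{l:words}(ii), so $H$ is abelian. Now
$f\in X_1[F,F]$ gives $a^N=x_1$, and therefore $x=a^N$. Consequently
$x^h=bx^hb^{-1}=(ba^hb^{-1})^N=x^{h+1}$, and $x=1$.

If $G$ is nontrivial, map $E'$ to $((F/R)\rtimes A)\times\Z$ by sending $x$ to
$X_0$, $a$ to $\tau$, and $b$ to $\gamma$ times a generator of $\Z$. The four
relations are respected because, in turn:
\begin{itemize}
\item $\gamma$ fixes $X_0$;
\item every $\bar\omega$ kills $X_0$ or $X_1$, so $[X_0,X_1]\in R$;
\item $\gamma\tau^h\gamma^{-1}=\tau^{gh}=\tau^{h+1}$; and
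\item $\tau^N=1$ and $f\in R$.
\end{itemize}
Some $q(i)$ has infinite order in $G$. Hence $X_i$, and with it $X_0$, has
infinite order in $F/R$. The image of $b$ projects to a generator of $\Z$, so
the commuting elements $x$ and $b$ are independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:one}]
Consider $\EE'[x\to b]$, which is computable from $w$. If $G$ is trivial, then
Proposition~\ref{p:E'} and Lemma~\ref{l:trefoil} give $x=b=c=d=1$, and then
$a^h=a^{h+1}$ gives $a=1$. Otherwise, the same two results show that the
infinite group $E'$ embeds in the group of $\EE'[x\to b]$. These presentations
therefore form an Adian--Rabin set.

The relation $[b,x]=1$ is redundant in them, because $b=c^2=d^3$ commutes with
$x=cd^{-1}$. Deleting it and eliminating the generators $b$ and $x$ leaves
\[
 \langle a,c,d\mid c^2=d^3,\ \ [x,axa^{-1}]=1,\ \ ba^hb^{-1}=a^{h+1},\ \
 a^N=\hat f\,\rangle,
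\]
where $b$ and $x$ abbreviate $c^2$ and $cd^{-1}$. The statement about manifolds
follows from Theorem~\ref{t:top} after adding $k-1$ copies of a relation.
\end{proof}

\begin{thebibliography}{GKKL11}

\bibitem[Bor69]{Bor} V.~V. Borisov. Simple examples of groups with unsolvable
word problem. \emph{Math. Notes} 6 (1969), 768--775.

\bibitem[Bri17]{Bri} M.~R. Bridson. Concise presentations of direct products.
arXiv:1710.05904, 2017.

\bibitem[CL06]{CL} A.~V. Chernavsky and V.~P. Leksine. Unrecognizability of
manifolds. \emph{Ann. Pure Appl. Logic} 141 (2006), 325--335.

\bibitem[Cor06]{Cor} Y. de Cornulier. Finitely presented wreath products and
double coset decompositions. \emph{Geom. Dedicata} 122 (2006), 89--108.

\bibitem[FHK26]{FHK} S. Friedl, T. Hirsch and M. Kegel. The unsolvability of the
homeomorphism problem. arXiv:2603.23630, 2026.

\bibitem[FQ90]{FQ} M.~H. Freedman and F. Quinn. \emph{Topology of 4-manifolds}.
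Princeton University Press, 1990.

\bibitem[Fre82]{Fre} M.~H. Freedman. The topology of four-dimensional manifolds.
\emph{J. Differential Geom.} 17 (1982), 357--453.

\bibitem[GKKL11]{GKKL} R.~M. Guralnick, W.~M. Kantor, M. Kassabov and
A. Lubotzky. Presentations of finite simple groups: a computational approach.
\emph{J. Eur. Math. Soc.} 13 (2011), 391--458.

\bibitem[Gor21]{Gor} C.~McA. Gordon. On the homeomorphism problem for
4-manifolds. \emph{New Zealand J. Math.} 52 (2021), 821--826.

\bibitem[KLR26]{KLR} M. Kegel, S.~Y. Li and Q. Ren. Small undecidable groups and
unrecognizable 4-manifolds. arXiv:2609.10461, 2026.

\bibitem[LS77]{LS} R.~C. Lyndon and P.~E. Schupp. \emph{Combinatorial group
theory}. Springer, 1977.

\bibitem[Mar60]{Mar} A.~A. Markov. Insolubility of the problem of homeomorphy.
In \emph{Proc. Internat. Congress Math. 1958}, 300--306. Cambridge University
Press, 1960.

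\bibitem[Mat67]{Mat} Yu.~V. Matiyasevich. Simple examples of undecidable
associative calculi. \emph{Soviet Math. Dokl.} 8 (1967), 555--557.

\bibitem[Mil92]{Mil} C.~F. Miller III. Decision problems for groups---survey and
reflections. In \emph{Algorithms and classification in combinatorial group
theory}, 1--59. Springer, 1992.

\bibitem[RS72]{RS} C.~P. Rourke and B.~J. Sanderson. \emph{Introduction to
piecewise-linear topology}. Springer, 1972.

\bibitem[Tan23]{Tan} M. Tancer. Simpler algorithmically unrecognizable
4-manifolds. arXiv:2310.07421, 2023.

\bibitem[Zie95]{Zie} G.~M. Ziegler. \emph{Lectures on polytopes}. Springer,
1995.

\end{thebibliography}
\end{document}
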